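\documentclass[12pt, oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title{Quantum Theta Functions for Crystallographic Reflection Groups}
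\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a symplectic lattice $\Lambda$ and a finite group $W$ generated by symplectic reflections of order two, we construct a consistent quantum wall structure on $\Lambda_\RR/W$, in any dimension and without a cluster structure. Its theta functions form a basis of a flat polynomial deformation of the $W$-invariants of the quantum torus, with positive structure constants when all reflections are conjugate. For Weyl groups we identify this deformation with the spherical double affine Hecke algebra, extending the rank one theta basis of \cite{Bou2,BC} to every reduced root system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wall structures are the main device by which mirror symmetry produces canonical bases. One decorates an integral affine manifold with singularities by walls carrying automorphisms of a torus. If the result is consistent, sums over broken lines give an algebra with a basis of theta functions. For log Calabi-Yau pairs this was carried out by Gross, Hacking and Keel in dimension two \cite{GHK}, and by Gross and Siebert in general \cite{GS}.

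When the affine manifold is symplectic, one expects the construction to deform to the quantum torus. Bousseau proved this for surfaces \cite{Bou1}. Davison and Mandel \cite{DM} proved it for cluster varieties, where the singularities have been moved to infinity as in \cite{GHKK}. In general, walls pass through the singular locus, and the scattering algorithm of \cite{KS1} does not guarantee consistency there. A basic case is the spherical double affine Hecke algebra (DAHA). In rank one, Bousseau found its wall structure and proved positivity of its theta basis \cite{Bou2}, and Bousseau and Chattopadhyay recently derived this structure from Gromov-Witten theory \cite{BC}. For $GL_2$ there is a cluster description \cite{DKKSS}. We know of no construction of theta functions for a general root system.

We give such a construction, in a setting which also includes complex reflection groups. Let $\Lambda$ be a lattice with a non-degenerate rational skew form $\omega$. A \emph{reflection} is an involution $s\in Sp(\Lambda)$ whose fixed space $\tau\subset\Lambda_\RR$ has codimension two. Let $W\subset Sp(\Lambda)$ be a finite group generated by reflections. To each reflection of $W$ we attach the rank two lattice $M_\tau=\frac12(1-s)\Lambda$, oriented so that $\omega|_{M_\tau}=\frac12\nu_\tau\det$ with $\nu_\tau>0$. Choose $N$ such that $N\omega$ is integral on $\Lambda$ and on every $M_\tau$, and put $\kk=\QQ(q^{1/N})$. The quantum torus $\TT$ has $\kk$-basis $z^m$, $m\in\Lambda$, with
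\[z^mz^{m'}=q^{\omega(m,m')}z^{m+m'}.\]
Let $R=\kk[\zeta_\tau]$, with one variable for each conjugacy class of reflections, and let $\fz\subset R$ be the ideal generated by these variables.

\begin{theorem}\label{mthm1}
There is a consistent $W$-invariant quantum wall structure on $\Lambda_\RR$, with initial walls \eqref{initial}, whose theta functions $\vartheta_p$, $p\in\Lambda/W$, form an $R$-basis of an associative algebra $\Theta$. Moreover:
\begin{enumerate}
\item $\Theta/\fz\Theta=\TT^W$, and $\vartheta_p$ reduces to $\sum_{p'\in Wp}z^{p'}$.
\item Each structure constant is a finite sum over pairs of broken lines.
\item The normalizer of $W$ in $Sp(\Lambda)$ acts on $\Theta$ by ring automorphisms, with $\sigma(\vartheta_p)=\vartheta_{\sigma p}$ and $\sigma(\zeta_\tau)=\zeta_{\sigma\tau}$.
\end{enumerate}
\end{theorem}

The deformation is non-trivial to first order in every direction, see Proposition \ref{nontriv}. Besides Weyl groups, the theorem applies for instance to the Shephard-Todd groups $G_{12},G_{24},G_{29},G_{31},G_{33},G_{34}$, and to $G(l,l,n)$ for $l=3,4,6$ and $n\ge3$. For such groups, Etingof's Hecke algebras of orbifolds \cite{Et} give flat formal deformations. Here the parameters are not formal and there is a preferred basis.

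If all reflections are conjugate, as in the groups just listed and in types $ADE$, we may rescale $\omega$ so that the next theorem applies.

\begin{theorem}\label{mthm2}
Suppose $\nu_\tau=1$ for all $\tau$, and write $\zeta_\tau=q+q^{-1}+u_\tau+u_\tau^{-1}$. Then all coefficients of broken lines, and all structure constants of $\Theta$, lie in $\NN[q^{\pm1/N},u_\tau^{\pm1}]$.
\end{theorem}

\begin{example}
Take $\Lambda=\ZZ^2$, $\omega=\frac12\det$ and $W=\{\pm1\}$. No scattering occurs, and we recover Bousseau's wall structure for the skein algebra of the once-punctured torus. For instance,
\[\vartheta_{(1,1)}\vartheta_{(-1,1)}=q\,\vartheta_{(0,2)}+q^{-1}\vartheta_{(2,0)}+\zeta.\]
\end{example}

For our main application, let $\Phi$ be an irreducible reduced root system whose short roots satisfy $(\alpha,\alpha)=2$. Let $L$ be its weight lattice, or let $L=\ZZ^n$ in the case of $GL_n$. The Weyl group acts diagonally on $\Lambda=L\oplus L$, preserving
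\[\omega((\lambda,\mu),(\lambda',\mu'))=(\lambda,\mu')-(\mu,\lambda').\]
The reflection in $\alpha$ has $\nu_\alpha=(\alpha,\alpha)/2$. Put $q_\alpha=q^{\nu_\alpha}$, and let $\bS$ be Cherednik's spherical DAHA over $K=\kk(\kappa_\alpha)$, with Macdonald parameters $q^2$ and $\kappa_\alpha^2$.

\begin{corollary}\label{mcr}
Under $\zeta_\alpha=q_\alpha+q_\alpha^{-1}-\kappa_\alpha^2q_\alpha^{-1}-q_\alpha\kappa_\alpha^{-2}$, there is an isomorphism $\Theta\otimes_RK\cong\bS$. It sends $\vartheta_{(\lambda,0)}$ to the orbit sum $m_\lambda(X)$ and $\vartheta_{(0,\mu)}$ to the Macdonald operator $m_\mu(Y)$. The group $SL_2(\ZZ)$ acts on $\bS$ by automorphisms permuting the theta basis. If $\Phi$ is simply laced, the structure constants lie in $\NN[q^{\pm1/N},(-\kappa^2)^{\pm1}]$.
\end{corollary}

Cautis and Williams construct a positive basis of the spherical DAHA from coherent sheaves, and conjecture that it is compatible with $S$-duality \cite{CW}. Their basis contains Weyl characters where ours contains orbit sums, and we do not prove their conjecture. We also do not identify our walls with Gromov-Witten invariants, or treat reflections of higher order.

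We begin with the plane transverse to a single $\tau$, where explicit formulas show that every invariant function deforms. We then build the wall structure order by order in $\fz$. The failure of consistency is a polyhedral chain of codimension two. The key step is that the rank one calculation prevents this chain from having boundary on the singular locus. It is therefore a cycle, and is cancelled by the walls it sweeps out. The same argument in codimension one shows that broken lines are consistent. Finally, for Weyl groups, we expand theta functions near a Lagrangian subspace and recognize them as difference operators in $\bS$.

\section{Acknowledgement}
The wall function \eqref{wallfn} is due to Bousseau \cite{Bou2}. Adding outgoing walls order by order, and controlling them by a function monotone along the flow, are ideas of Kontsevich and Soibelman \cite{KS1,KS2}. Our use of broken lines follows \cite{CPS,GHK,GHKK}. Theorem \ref{mthm2} rests on the positivity theorem of \cite{DM}, and Lemma \ref{residue} is a spherical form of the residue description of Hecke algebras in \cite{GKV}.

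\section{Algebraic and tropical preliminaries}

Write $V=\Lambda_\RR$, and let $\Delta$ be the union of the spaces $\tau$. The group $W$ preserves a Hermitian structure with imaginary part $\omega$, so it is a complex reflection group with all determinants $\pm1$. Stabilizers are generated by reflections \cite{St}. Thus $W$ acts freely off $\Delta$, and a point on exactly one $\tau$ has stabilizer of order two. Distinct spaces $\tau$ meet in codimension four.

Let $\langle\ ,\ \rangle$ be an invariant inner product for which the non-zero vectors of each $M_\tau$ have length at least $1$. Given $\tau$, let $E=E_\tau$ be the span of $M_\tau$. The decomposition $V=\tau\oplus E$ is orthogonal for both forms, and we write $x=x_\tau+x_E$. Accordingly $z^m=z^{m_\tau}z^{m_E}$, and every series has \emph{$\tau$-components}, which are series in the monomials of $M_\tau$. The symbol $\perp$ applied to vectors or cones in $V$ refers to $\omega$. Put
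\[C_x=\sum_{w\in W}\RR_{\ge0}(wx-x),\qquad \varphi(x)=\sum_\tau|x_{E_\tau}|,\qquad o(x,m)=-d\varphi_x(m).\]
The last expression is defined for $x\notin\Delta$, and is continuous in $x$ and linear in $m$.

\begin{lemma}\label{cones}
\begin{enumerate}
\item Let $y$ lie on at most one $\tau$. There is $c_0>0$ such that for $x$ near $y$ and $m\in C_x$,
\[|m|\le-c_0\langle y,m\rangle\ \text{ if }y\notin\Delta,\qquad \dist(m,-\RR_{\ge0}x_E)\le-c_0\langle y,m\rangle\ \text{ if }y\in\tau.\]
The condition $m\in C_x$ is closed on $(V\setminus\Delta)\times V$.
\item If $m\in C_x$, then $\langle x,m\rangle\le0$, and $m\in C_{x-rm}$ for all $r\ge0$.
\item We have $|o(x,m)|\le\varphi(m)$, and $o(x-rm,m)$ is non-decreasing in $r$. If $x_E\in\RR_{>0}v$, then $o(x,-v)\ge|v|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m=\sum c_w(wx-x)$ with $c_w\ge0$. The pairing $\langle y,wx-x\rangle$ vanishes if $wy=y$, and is otherwise negative and bounded away from zero. This bounds the $c_w$ with $wy\ne y$ by a multiple of $-\langle y,m\rangle$. As $sx-x=-2x_E$, we obtain (1).

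The first claim of (2) is clear. For the second, note that $x+\epsilon m\in\conv(Wx)$ for small $\epsilon>0$. Every invariant convex function $\psi$ thus satisfies $\psi(x+\epsilon m)\le\psi(x)$, and so $\psi(x)\le\psi(x-rm)$. Hence $x\in\conv(W(x-rm))$, as required.

The first two claims of (3) hold because $\varphi$ is a seminorm. For the last, $\varphi(x)-|x_E|$ is convex and $s$-invariant, so it is non-decreasing along $x_\tau+\RR_{\ge0}v$.
\end{proof}

A point of a rational cone is \emph{generic} if every rational hyperplane through it contains the cone. Paths have generic endpoints in $V$, cross rational hyperplanes transversally, and avoid rational subspaces of codimension two. A \emph{chain} is a finite linear combination of cooriented rational polyhedral cones of one dimension, up to subdivision. A function on generic points is \emph{constructible} if it is constant on the maximal cones of some finite rational fan.

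\begin{definition}
A \emph{wall} is a triple $(\fd,n,c)$, where $n\in\Lambda\setminus0$ is the \emph{exponent}, $c\in\fz$, and $\fd\subset n^\perp$ is a rational polyhedral cone of codimension one in $V$ with $n\in C_x$ for all $x\in\fd\setminus\Delta$. Its \emph{order} is the infimum of $o(x,n)$ over these $x$. A \emph{wall structure} is a collection of walls of order at least $1$, only finitely many of which have order below any given bound.
\end{definition}

A wall with exponent $n$ has order at most $\varphi(n)$, so these walls form a chain. We identify wall structures having the same chains.

Call a convex open set $U\subset V\setminus\Delta$ \emph{small} if the cones $C_x$, $x\in U$, lie in a single closed strictly convex cone $\mathcal C$. By Lemma \ref{cones}, small sets cover $V\setminus\Delta$. If $y$ lies on exactly one $\tau$ and $J\subset E$ is a closed strictly convex cone, the points near $y$ with $x_E$ in the interior of $J$ also form a small set. Over $U$ we work with series supported in finitely many translates of $\mathcal C$. Any given coefficient is then affected by only finitely many walls.

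For a path $\gamma$ in a small set, let $\fp_\gamma$ be the product of the factors $\exp(\pm cz^n)$ over the walls crossed. Later factors stand on the left, and the sign is $+$ when $\omega(n,\cdot)$ decreases. The structure is \emph{consistent} if $\fp_\gamma=1$ for all loops in small sets. We write $\Ad(g)h=ghg^{-1}$.

Put $q_\tau=q^{\nu_\tau}$, write $\zeta_\tau=q_\tau+q_\tau^{-1}-t-t^{-1}$, and define
\begin{equation}\label{wallfn}
c_{\tau,j}=\frac{q_\tau^j+q_\tau^{-j}-t^j-t^{-j}}{j(q_\tau^j-q_\tau^{-j})}\in\fz,\qquad
f_\tau(y)=1+\frac{\zeta_\tau y}{(1-q_\tau y)(1-q_\tau^{-1}y)}.
\end{equation}
Let $g_\tau(y)=\exp\sum_{j\ge1}c_{\tau,j}y^j$. Taking logarithms shows that $f_\tau(y)=g_\tau(q_\tau y)/g_\tau(q_\tau^{-1}y)$. So if $y=z^n$ and $\omega(n,m)=\pm r\nu_\tau$ with $r\in\NN$, then
\begin{equation}\label{conj}
\Ad(g_\tau(y)^{\pm1})z^m=z^m\prod_{i=1}^rf_\tau(q_\tau^{\pm(2i-1)}y).
\end{equation}
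The \emph{initial walls} of $\tau$ are
\begin{equation}\label{initial}
(\tau+\RR_{\ge0}v,\ -2jv,\ c_{\tau,j}),\qquad v\in M_\tau\text{ primitive},\ j\ge1.
\end{equation}
Such a wall has order at least $2j|v|$, so the initial walls form a wall structure.

\section{Compatible families in rank one}

Fix $\tau$. In this section we work in the plane $E$ with the initial walls of $\tau$, and write $q,\zeta,f,M$ for $q_\tau,\zeta_\tau,f_\tau,M_\tau$. With $A=q^{1/2}$ we have $z^vz^w=A^{\det(v,w)}z^{v+w}$. Crossing the ray through a primitive vector $v$ anticlockwise contributes $g_v=g_\tau(z^{-2v})$. A \emph{sector} is a strictly convex rational cone of dimension two.

\begin{definition}
A \emph{plane family} $h$ assigns to each irrational ray $\theta$ a formal $R$-linear combination $h_\theta$ of the $z^m$, $m\in M$, subject to two conditions:
\begin{enumerate}
\item $h_{-\theta}$ is obtained from $h_\theta$ by $m\mapsto-m$.
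\item For each sector $J$, the supports of the $h_\theta$ with $\theta\subset J$ stay within a bounded distance of $-J$.
\end{enumerate}
It is \emph{compatible} if $h_{\theta'}=\Ad(\fp_{\theta\theta'})h_\theta$ whenever $\fp_{\theta\theta'}$ is the product along an arc from $\theta$ to $\theta'$ in a sector.
\end{definition}

For $v$ primitive and $\det(v,w)=1$, define elements $b_v=b_{-v}$ and $b_w=b_{-w}$ in two \emph{charts} $v^+$ and $v^-$, thought of as lying just anticlockwise and just clockwise of $v$:
\begin{equation}\label{charts}
b_v=z^v+z^{-v}\ \text{ in }v^\pm,\qquad
b_w=\begin{cases}z^w+\Ad(g_v)z^{-w}&\text{in }v^+,\\ \Ad(g_v^{-1})z^w+z^{-w}&\text{in }v^-.\end{cases}
\end{equation}
Clearly $\Ad(g_v)$ carries the chart $v^-$ to the chart $v^+$.

\begin{proposition}\label{rankone}
Let $e_1,e_2$ be an oriented basis of $M$. The elements $b_{e_1},b_{e_2}$ of the chart $e_1^+$ extend to compatible plane families. Their reductions modulo $\fz$ generate the algebra of Laurent polynomials invariant under $m\mapsto-m$.
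\end{proposition}

\begin{proof}
Let $\det(v,w)=1$. In the chart $v^+$ the skein relations of \cite{BP} hold:
\begin{gather}
b_vb_w=Ab_{w+v}+A^{-1}b_{w-v},\qquad b_wb_v=A^{-1}b_{w+v}+Ab_{w-v},\label{rel1}\\
b_{w+v}b_{w-v}=qb_w^2+q^{-1}b_v^2+\zeta-2q-2q^{-1}.\label{rel2}
\end{gather}
Indeed, $b_{w+kv}=z^{w+kv}+z^{-w-kv}f(qy)$ with $y=z^{-2v}$. This gives \eqref{rel1}, and the terms of \eqref{rel2} of degree $\pm2$ in $w$. The terms of degree zero amount to
\[(q^{-1}y^{-1}-q)(f(qy)-1)+(q^{-1}y-q)(f(q^{-1}y)-1)=\frac{\zeta}{1-y}-\frac{\zeta y}{1-y}=\zeta.\]
The automorphism which exchanges $v$ with $w$ and inverts $A$ carries $v^+$ to $w^-$ and preserves the relations. So they also hold in $w^-$.

Let $I$ be the ideal generated by $z^{-2v-2w}$ in the ring of power series in $z^{-2v},z^{-2w}$, and give these two variables degree one. We claim that some $g_{v,w}\in1+I$ conjugates the pair $(b_v,b_w)$ in $v^+$ to the same pair in $w^-$. After removing the leading monomials $z^v,z^w$, the two pairs agree modulo $I$. Suppose they have been made to agree below degree $d$, and let $(\delta_v,\delta_w)$ be the degree $d$ part of their difference. Express $b_{w\pm v}$ by \eqref{rel1}, and compare the two instances of \eqref{rel2} relative to $z^{2v+2w}$. The right hand sides agree through degree $d$, and $z^{-v-w}b_{w-v}$ has no constant term. Hence the two elements $z^{-v-w}b_{w-v}$ agree through degree $d$, which means
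\[A(\delta_wz^v+z^w\delta_v)=A^{-1}(\delta_vz^w+z^v\delta_w).\]
For each monomial $z^n\in I$, this is a non-zero linear equation on the coefficients of $z^{v+n}$ in $\delta_v$ and $z^{w+n}$ in $\delta_w$. Its solutions are the multiples of $([z^n,z^v],[z^n,z^w])$. So a further conjugation removes the difference in degree $d$, and the claim follows.

The series $g_{v,w}$ is unique among power series with constant term $1$. Indeed, the lowest non-constant part of a series commuting with $b_v,b_w$ would commute with $z^v,z^w$. By \eqref{rel1}, $g_{v,w}$ also matches the elements $b_{w\pm v}$ of the two charts. Uniqueness now gives
\[g_{v,w}=g_{v+w,w}\,g_{v+w}\,g_{v,v+w}.\]
Iterating, $g_{v,w}$ is the ordered product over all walls strictly between $v$ and $w$. Applying this to the four quadrants shows that transporting $b_{e_1},b_{e_2}$ into each quadrant gives compatible families, which are symmetric under $m\mapsto -m$.

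By \eqref{rel1} and Farey subdivision, for any oriented basis $v,w$ in a quadrant, the pairs $b_{e_1},b_{e_2}$ and $b_v,b_w$ generate the same algebra. Every sector is a finite union of cones on such bases, which gives the support condition. Modulo $\fz$, this algebra contains $z^v+z^{-v}$ for all primitive $v$, hence for all $v$.
\end{proof}

\begin{lemma}\label{circle}
Let $h$ be a plane family which is compatible modulo $\fz^k$.
\begin{enumerate}
\item Modulo $\fz^k$, the family $h$ is a polynomial over $R$ in $b_{e_1},b_{e_2}$.
\item If $\theta_0,\dots,\theta_r=\theta_0$ go once around the origin in steps of angle less than $\pi$, then
\[\sum_i\big(h_{\theta_{i+1}}-\Ad(\fp_{\theta_i\theta_{i+1}})h_{\theta_i}\big)\equiv0\pmod{\fz^{k+1}}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $h\equiv0$ modulo $\fz^i$, with $i<k$. Then modulo $\fz^{i+1}$ the series $h_\theta$ is independent of $\theta$. Its support stays near both $J$ and $-J$, so it is a symmetric Laurent polynomial. By Proposition \ref{rankone} we can subtract a polynomial in $b_{e_1},b_{e_2}$ so that $h\equiv0$ modulo $\fz^{i+1}$. This proves (1). For (2) we may therefore assume $h\equiv0$ modulo $\fz^k$. Then the $\fp$'s act trivially modulo $\fz^{k+1}$, and the sum telescopes.
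\end{proof}

\section{Construction of the wall structure}

\begin{proposition}\label{walls}
The initial walls extend to a consistent wall structure $\mathscr S$, invariant under the normalizer of $W$, with exponents in $\sum_\tau2M_\tau$ and the following properties.
\begin{enumerate}
\item[(a)] If $y$ lies on exactly one $\tau$, every wall through $y$ whose exponent satisfies $\langle y,n\rangle=0$ is an initial wall of $\tau$.
\item[(b)] The exponent of any other than an initial wall is a sum of exponents $n_i$ of walls through a common point off $\Delta$, with $\omega(n_i,n_j)\ne0$ for some $i,j$.
\end{enumerate}
\end{proposition}

We argue by induction on $k\ge1$. Suppose we have added walls with coefficients of degree less than $k$ in the $\zeta_\tau$, and that the result has all the stated properties, except that it is only consistent modulo $\fz^k$. For $k=1$ the initial walls suffice.

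\subsection{The defect cycle}
Let $x\notin\Delta$ be a generic point of a rational subspace of codimension two. Let $\fp_x$ be the product around this subspace, using only walls through $x$. The coefficient of $z^n$ in $\log\fp_x$ involves only walls of order at most $\varphi(n)$. Choose a complete rational fan in which these walls and $\Delta$ are unions of cones. For each cone $\fj\not\subset\Delta$ of codimension two, let $e_n(\fj)$ be the degree $k$ part of this coefficient. This defines the \emph{defect chain} $e_n$, in which cones contained in $\Delta$ have coefficient zero.

By the Baker-Campbell-Hausdorff formula, $\log\fp_x$ is a Lie series in the terms $cz^n$. Its linear part vanishes in degree $k$, because initial walls have no boundary off $\Delta$ and the other walls have smaller degree. Therefore:
\begin{equation}\label{split}
\begin{gathered}
\text{if }e_n(\fj)\ne0,\text{ then }n=n_1+\dots+n_r\text{ for exponents }n_i\text{ of walls containing }\fj,\\
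\text{with }\omega(n_i,n_j)\ne0\text{ for some }i,j.
\end{gathered}
\end{equation}

For loops $\gamma$ in a small set we have $\fp_\gamma\equiv1$ modulo $\fz^k$. Thus, modulo $\fz^{k+1}$, the coefficient of $z^n$ in $\fp_\gamma$ is additive in $\gamma$. As it depends on finitely many walls, it equals the intersection number of $e_n$ with a disc bounded by $\gamma$ in that small set.

\begin{lemma}\label{cycle}
The chain $e_n$ is a cycle in $V$.
\end{lemma}

\begin{proof}
Let $\rho$ be a cone of codimension three, with generic point $y$. We must show that $e_n$ has intersection number zero with a small sphere linking $\rho$ at $y$. If $y\notin\Delta$, the sphere lies in a small set and we are done. Otherwise $\rho$ lies in exactly one $\tau$.

We may discard the walls not containing $y$, and replace the others by their tangent cones at $y$. Choose $\eta\in\tau$ outside the span of $\rho$, so that $\RR\eta\oplus E$ is a transversal to $\rho$. The exponent $m$ of a remaining wall lies in $\rho^\perp$. Hence $m_\tau$ lies on the line $\rho^\perp\cap\tau$, on which $\omega(\cdot,\eta)$ is non-zero. Suppose this wall contains $r\eta+\xi$, with $\xi\in E$ a unit vector. Then
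\[r\,\omega(m_\tau,\eta)=-\omega(m_E,\xi),\]
and by Lemma \ref{cones}(1) the right hand side is at most a constant times $|m_\tau|$ in absolute value. If $m_\tau=0$, the wall is an initial wall of $\tau$ by (a). So there is $r_0$ such that only initial walls of $\tau$ meet the region $|r|\ge r_0|x_E|>0$.

Take for our sphere the cylinder $|r|\le r_0$, $|x_E|=1$, together with its two caps. The caps do not meet $e_n$. For an irrational ray $\theta$, let $h_\theta$ be the product along the segment of the cylinder over $\theta$, from $r=r_0$ to $r=-r_0$. The inequality $\dist(m,-\theta)\le-c_0\langle y,m\rangle$ is preserved under sums, so it holds on the support of $h_\theta$. Together with $s$-invariance, this shows that the $\tau$-components of $h$ are plane families.

Cut the cylinder into rectangles along segments over $\theta_0,\dots,\theta_r=\theta_0$. Each rectangle lies in a small set, and the product around its boundary is
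\[h_{\theta_i}^{-1}\,\fp_{\theta_i\theta_{i+1}}^{-1}\,h_{\theta_{i+1}}\,\fp_{\theta_i\theta_{i+1}},\]
since both ends see only the rank one structure. This product is $1$ modulo $\fz^k$, so $h$ is compatible modulo $\fz^k$. Modulo $\fz^{k+1}$ it equals $1+h_{\theta_{i+1}}-\Ad(\fp_{\theta_i\theta_{i+1}})h_{\theta_i}$. By Lemma \ref{circle}(2), the intersection numbers of $e_n$ with the rectangles sum to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{walls}]
By \eqref{split}, the support of $e_n$ lies in $n^\perp$, and $n\in C_x$ at its points off $\Delta$. In particular $\langle x,n\rangle\le0$ on the support, so $(x,r)\mapsto x-rn$ is proper there for $r\ge0$. Since $e_n$ is a cycle, the chain
\[\sum_{\fj:\ n\notin\operatorname{span}\fj}e_n(\fj)\,(\fj-\RR_{\ge0}n)\]
has boundary $\pm e_n$. Add its cells as walls with exponent $n$, with the sign which cancels $e_n$. Modulo $\fz^{k+1}$ the new factors are central. Doing this for every $n$ therefore gives consistency modulo $\fz^{k+1}$. The chains involve no choices, so invariance is preserved.

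The new walls satisfy $n\in C_x$ by Lemma \ref{cones}(1) and (2). By Lemma \ref{cones}(3), the order of a new wall is at least the sum of the orders in any decomposition \eqref{split}. So a new wall of order at most $d$ comes from products of at most $d$ walls of order at most $d-1$. If the latter are finite in number, there are finitely many possible exponents $n$ and degrees $k$. By induction on $d$, each stage is a wall structure, and so is the union $\mathscr S$ of all stages.

Property (b) and the statement about exponents follow from \eqref{split}. For (a), let $y=x-rn$ lie on a new wall, with $x\in\fj$, and suppose $\langle y,n\rangle=0$. Since $\langle x,n\rangle\le0$, we get $r=0$. Then $\langle y,n_i\rangle=0$ for all $i$ in \eqref{split}. By induction the $n_i$ belong to initial walls of $\tau$. These all contain $\fj\not\subset\tau$, so the $n_i$ are proportional, contradicting \eqref{split}.
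\end{proof}

\section{Proof of Main Theorems}

\begin{definition}
Let $p\in\Lambda\setminus0$ and let $x\in V$ be generic. A \emph{broken line} for $p$ ending at $x$ is a piecewise linear path $(-\infty,0]\to V$ with endpoint $x$, with a monomial $cz^m$ on each of its finitely many linear pieces, such that:
\begin{enumerate}
\item The velocity on each piece is $-m$.
\item The first monomial is $z^{p'}$ for some $p'\in Wp$.
\item At a bend, $cz^m$ is replaced by another term of $\Ad(\fp)(cz^m)$, where $\fp$ is the product over the walls of $\mathscr S$ crossed at that point.
\end{enumerate}
Let $\vartheta_{p,x}$ be the sum of the final monomials of these broken lines, and put $\vartheta_{0,x}=1$.
\end{definition}

As $x$ is generic, broken lines avoid rational subspaces of codimension two, and in particular $\Delta$. We write $F[m]$ for the coefficient of $z^m$ in $F$.

\begin{lemma}\label{support}
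The coefficient $\vartheta_{p,x}[m]$ is a finite sum and is constructible in $x$. It vanishes unless $m\in\conv(Wp)+C_x$.
\end{lemma}

\begin{proof}
Along a broken line, $o(\cdot,m)$ starts at no less than $-\varphi(p)$ and is non-decreasing on linear pieces. At a bend it grows by at least the sum of the orders of the walls used. A bound on its final value thus bounds the number of bends and leaves finitely many walls. This proves the first claim.

Choose $\ell\in V$ with $\langle\ell,x\rangle>\langle\ell,wx\rangle$ for all $w\ne1$, and put $\psi=\max_w\langle w\ell,\cdot\rangle$. For general $\ell$, this invariant convex function is differentiable at the bends. The quantity $d\psi(m)$ starts at no more than $\psi(p)$, and is non-increasing on linear pieces. It is also non-increasing at a bend $x'$, since $d\psi_{x'}\le0$ on $C_{x'}$. Hence $\langle\ell,m\rangle\le\psi(p)$ at the end. Such $\ell$ are dense in the polar cone of $C_x$, which gives the second claim.
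\end{proof}

We will use the following observation twice. Crossing a hyperplane containing $m$ conjugates by series in monomials $z^n$ with $\omega(n,m)=0$. Therefore
\begin{equation}\label{tangent}
\text{crossing a hyperplane which contains }m\text{ does not change the coefficient of }z^m.
\end{equation}

\begin{proposition}\label{compatible}
For a path $\gamma$ from $x$ to $x'$ in a small set, $\vartheta_{p,x'}=\Ad(\fp_\gamma)\vartheta_{p,x}$.
\end{proposition}

\begin{proof}
Assume this holds modulo $\fz^k$, and fix $m$. Choose a fan adapted to $\Delta$, to $\vartheta_p[m]$, and to the walls of order at most $\varphi(p)+\varphi(m)$. Modulo $\fz^{k+1}$, the quantity
\[(\vartheta_{p,x'}-\Ad(\fp_\gamma)\vartheta_{p,x})[m]\]
is additive in $\gamma$. It is the intersection number of $\gamma$ with a chain $d_m$ supported on the codimension one cones of the fan. We show that $d_m=0$.

By consistency, $d_m$ has no boundary off $\Delta$. Let $y$ be a generic point of some $\tau$. Walls through $y$ have exponents in $E$, so by Proposition \ref{walls}(a) they are the initial walls of $\tau$. Put $h_\theta=\lim_{\epsilon\to0}\vartheta_{p,y+\epsilon\xi}$ for $0\ne\xi\in\theta$, the limit being taken coefficientwise. By Lemmas \ref{cones}(1) and \ref{support}, the $\tau$-components of $h$ are plane families, and they are compatible modulo $\fz^k$. Lemma \ref{circle}(2) says that $d_m$ has no boundary along $\tau$ either. So $d_m$ is a cycle, and records the jumps of a constructible function $a$.

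Consider a generic point of a cone transverse to $m$, crossed in the direction $-m$. There the desired identity for the coefficient of $z^m$ is just the bending rule. Thus all cones of $d_m$ are parallel to $m$, and $a$ is constant along lines in direction $m$.

For large $r$, the point $x+rm$ lies in a maximal cone containing $m$. A broken line ending in such a cone with final exponent $m$ has no bend, since its last piece, traced backwards, never leaves the cone. So $\vartheta_p[m]$ has the same value on all these cones, namely $1$ if $m\in Wp$ and $0$ otherwise. They are connected through facets containing $m$, on which $d_m$ vanishes by \eqref{tangent}. Hence $a$ is constant and $d_m=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm1}]
Let $\Theta$ be the $R$-span of the families $\vartheta_p=(\vartheta_{p,x})_x$, and multiply families pointwise. Let $F$ be a linear combination of theta functions and products of two theta functions. The argument of Lemma \ref{support} shows that $F[r]$ is constructible. By Proposition \ref{compatible} and \eqref{tangent}, it takes a single value $\lambda_r(F)$ at generic points near $r$. The proof of Proposition \ref{compatible} shows that $\lambda_r(\vartheta_p)$ is $1$ for $r\in Wp$ and $0$ otherwise. In particular, the $\vartheta_p$ are independent.

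If all $\lambda_r(F)$ vanish, then $F=0$. Indeed, if $F\equiv0$ modulo $\fz^k$, then $F_x$ is independent of $x$ modulo $\fz^{k+1}$, and so vanishes modulo $\fz^{k+1}$.

If $\lambda_r(\vartheta_p\vartheta_{p'})\ne0$, then $r\in\conv(Wp)+\conv(Wp')+C_x$ for $x$ arbitrarily near $r$. Pairing with $x$ gives $|r|\le|p|+|p'|$. We conclude that
\begin{equation}\label{product}
\vartheta_p\vartheta_{p'}=\sum_{r\in\Lambda/W}\Big(\sum cc'q^{\omega(m,m')}\Big)\vartheta_r,
\end{equation}
with both sums finite. The inner sum runs over pairs of broken lines for $p$ and $p'$ which end at a fixed generic point near $r$, with final monomials $cz^m$, $c'z^{m'}$ and $m+m'=r$. This proves that $\Theta$ is an algebra, and gives (2). Modulo $\fz$ no bends occur, which gives (1). Finally, (3) follows from the invariance of $\mathscr S$.
\end{proof}

Now assume all $\nu_\tau=1$. Then $\omega(n,m)\in\ZZ$ for every wall exponent $n$ and every $m\in\Lambda$. For $l\in\ZZ$ put
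\[\Psi_l(y)=\exp\sum_{j\ge1}\frac{(-1)^{(j-1)(l+1)}q^{jl}y^j}{j(q^j-q^{-j})}.\]
A \emph{positive factor} is a series $\Psi_l(\mathbf uz^n)$, where $\mathbf u$ is a Laurent monomial in the $u_\tau$. The ratio $\Psi_l(qy)/\Psi_l(q^{-1}y)$ is $1+q^ly$ for $l$ even and $(1-q^ly)^{-1}$ for $l$ odd. The analogue of \eqref{conj} thus shows that positive factors bend broken lines with coefficients in $\NN[q^{\pm1},u_\tau^{\pm1}]$. Note that
\begin{equation}\label{initpos}
g_\tau(y)=\Psi_0(u_\tau y)\,\Psi_0(u_\tau^{-1}y)\,\Psi_1(y)\,\Psi_{-1}(y).
\end{equation}

\begin{theorem}[Davison-Mandel \cite{DM}]\label{DM}
Let $n_1,\dots,n_r$ lie in a strictly convex cone in a rank two lattice on which $\omega$ is integral and non-zero, with $\omega(n_i,n_j)\ge0$ for $i<j$. A product of positive factors with exponents $n_1,\dots,n_r$, in this order, equals a possibly infinite product of positive factors in the opposite order of slopes.
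\end{theorem}

This is the preservation of positivity under scattering proved in \cite{DM}. It is also their positivity theorem for refined Donaldson-Thomas invariants, applied to the quiver with $\omega(n_i,n_j)$ parallel arrows for each $i<j$ and a loop at each vertex with $l$ odd. The monomials $\mathbf u$ are inserted by rescaling the variables of the quiver.

\begin{proof}[Proof of Theorem \ref{mthm2}]
Let $x$ be a generic point of a rational hyperplane. The exponents of the walls through $x$ lie on one ray. Let $g_x$ be the product of their factors $\exp(cz^n)$. By \eqref{product}, it suffices to show that $g_x$ is a product of positive factors. There are unique $\Omega_n(x)\in\QQ(q)[u_\tau^{\pm1}]$ with
\[\log g_x=\sum_{n}\sum_{j\ge1}\frac1j\,\sigma_j\Big(\frac{\Omega_n(x)}{q-q^{-1}}\Big)z^{jn},\qquad\sigma_j(q)=-(-q)^j,\quad\sigma_j(u_\tau)=u_\tau^j.\]
We must show that $\Omega_n(x)\in\NN[q^{\pm1},u_\tau^{\pm1}]$. Since $\Omega_n$ depends only on walls with exponents $n/j$, it is constructible on $n^\perp$ and vanishes where $o(x,n)<1$. We use induction on $\lfloor o(x,n)\rfloor$.

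Follow the ray $x+\RR_{\ge0}n$, along which $o(\cdot,n)$ is non-increasing. If the ray avoids $\Delta$, then $o(\cdot,n)$ tends to $-\varphi(n)$, so $\Omega_n$ is eventually zero. Otherwise it first meets $\Delta$ at a generic point of some $\tau\subset n^\perp$. Near that point $\Omega_n$ is positive or zero, by Proposition \ref{walls}(a) and \eqref{initpos}.

Now return along the ray to $x$. The value of $\Omega_n$ changes at finitely many points $y\notin\Delta$, each generic in a cone $\fj$ of codimension two whose span does not contain $n$. As $n\in\fj^\perp$, the plane $\fj^\perp$ is symplectic and transverse to $\fj$. In this plane, a wall through $y$ with exponent $n'$ consists of an incoming ray $\RR_{\ge0}n'$, an outgoing ray $-\RR_{\ge0}n'$, or both. Consistency says that the product over the incoming rays, ordered as in Theorem \ref{DM}, equals the product over the outgoing rays in the opposite order.

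The outgoing value of $\Omega_n$ depends only on its incoming value, and on the finitely many incoming $\Omega_{n'}$ for which $n-n'$ is a non-empty sum of exponents of walls through $y$. These satisfy $o(y,n')\le o(x,n)-1$, so they are positive or zero by induction. After discarding the other incoming factors, Theorem \ref{DM} shows that $\Omega_n$ stays in $\NN[q^{\pm1},u_\tau^{\pm1}]$ as we pass $y$.
\end{proof}

\section{Non-triviality of the deformation}

\begin{proposition}\label{nontriv}
Substitute $\zeta_\tau=\epsilon k_\tau$, with $\epsilon^2=0$ and $k_\tau\in\kk$ not all zero. The resulting first order deformation of $\TT^W$ is non-trivial.
\end{proposition}

\begin{proof}
A trivialization would expand at each generic $x$ as $F\mapsto F+\epsilon\partial_xF$, for a derivation $\partial_x:\TT^W\to\mathbb M$. Here $\mathbb M$ consists of the series supported in finitely many translates of a strictly convex cone $\mathcal C$. We choose $\mathcal C$ to contain $C_{x'}\setminus0$ in its interior for all $x'$ near $x$.

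The algebra $\TT$ is simple and $W$ acts by outer automorphisms. So $\TT$ is projective over $\TT^W$, and $\TT\otimes_{\TT^W}\TT=\bigoplus_w\TT w$, see \cite[Chapter 2]{Mo}. Therefore $HH^i(\TT^W,\mathbb M)=\bigoplus_wH^i(\Lambda,\mathbb M)$, where $m\in\Lambda$ acts in the summand $w$ by $F\mapsto z^{wm}Fz^{-m}$. For $w\ne1$, choose $m$ with $wm-m\in\mathcal C\setminus0$. The action of $m$ minus the identity is then invertible, so this summand vanishes. For $w=1$, only constants contribute.

Thus $\partial_x$ is the sum of a derivation which rescales monomials and $[a_x,\cdot]$, for a unique series $a_x$ without constant term. By Proposition \ref{compatible}, the jumps of $a_x[n]$ are given by the first order walls with exponent $n$. Take $n=-2v$, with $v\in M_\tau$ primitive and $k_\tau\ne0$. There is exactly one such wall, and a loop around $\tau$ crosses it once. This is impossible for a single-valued function.
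\end{proof}

\section{Theta bases of double affine Hecke algebras}

We now take $\Lambda=L\oplus L$, with points $x=(x_1,x_2)$, and let $Q\subset L$ be the root lattice. Note that $(L,\alpha^\vee)=\ZZ$ for every root. Put $X^\lambda=z^{(\lambda,0)}$ and $D^\mu=z^{(0,\mu)}$. Then $D^\mu$ acts on $K(X)$ by $X^\lambda\mapsto q^{-2(\lambda,\mu)}X^\lambda$. Let $\mathcal D$ be the algebra of finite sums $P=\sum P_\mu D^\mu$ with $P_\mu\in K(X)$. The \emph{shifts} of $P$ are the $\mu$ with $P_\mu\ne0$, and $P$ is \emph{homogeneous} if they lie in one coset of $Q$.

We recall the polynomial representation, see \cite{Ch} and \cite[Chapter 4]{Mac}. Affine roots are the functions $a(\mu)=(\alpha,\mu)+k$ with $k\in\nu_\alpha\ZZ$, written $a=\alpha+k$. Put
\[X^a=q^{2k}X^\alpha,\qquad c_a=\frac{\kappa_\alpha^{-1}-\kappa_\alpha X^a}{1-X^a},\qquad c^+_\mu=\prod_{a(0)\ge0>a(\mu)}c_a.\]
The DAHA $H$ is the algebra of operators on $K(X)$ generated by $K[X]$, the length zero elements of $W\ltimes L$, and $T_a=\kappa_\alpha+c_a(s_a-1)$ for the simple affine roots $a$. It preserves $K[X]$. Its symmetrizing idempotent $e$ projects onto $K(X)^W$. Restricting to $K(X)^W$ identifies $\bS=eHe$ with a subalgebra of $\mathcal D^W$, spanned by homogeneous elements.

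\begin{lemma}\label{residue}
Let $P\in\mathcal D$ be homogeneous, with $P(K[X]^W)\subset K[X]$.
\begin{enumerate}
\item The poles of $P_\mu$ are simple, and lie on divisors $X^a=1$ for which $s_a\mu\ne\mu$ is a shift.
\item $P\in\bS$ if and only if $P$ preserves $K[X]^W$ and each $P_\mu$ vanishes on the zeros of $c^+_\mu$.
\item If $P\in\bS$ and $\mu$ is a shift of maximal norm, then $P_\mu\in c^+_\mu K[X]^{W_\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a prime divisor of the torus $\operatorname{Spec}K[X]$, with local ring $\mathcal O$. Extend the $D^\mu$ to $\mathcal O$-algebra maps $\mathcal O\otimes K[X]^W\to\mathcal O$. If the maps for two shifts $\mu\ne\mu'$ agree on $Z$, then $Z$ is fixed pointwise by an element of $W\ltimes Q$ taking $\mu$ to $\mu'$. As $q$ is generic, this element is a reflection $s_a$, and $Z\subset\{X^a=1\}$. So there is at most one such $\mu'$ for each $\mu$. Apply $P$ to an element which $D^\mu$ sends to a unit and which all shifts other than $\mu,\mu'$ send to zero. If there is no $\mu'$, we get $P_\mu\in\mathcal O$. Otherwise $a(\mu)\ne0$, so the quotient by $W$ is \'etale at the translate by $\mu$ of the generic point of $Z$. Hence $D^\mu F-D^{\mu'}F$ vanishes to order exactly one for some invariant $F$. Multiplying our element by $1\otimes F-D^{\mu'}F\otimes1$ proves (1).

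For (2), consider the span $\mathcal M$ of those $P$ as in the statement for which $P_\mu$ vanishes on $c_a=0$ whenever $a$ is positive and $a(\mu)<0$. It contains $1$. It is stable under composition with elements of $H$, by (1) and the formula
\[(T_aP)_\mu=(\kappa_\alpha-c_a)P_\mu+c_a\,s_a(P_{s_a\mu}).\]
Let $\ell(\mu)$ be the number of positive $a$ with $a(\mu)<0$, and let $c_\mu$ be the product of the corresponding $c_a$. Recall that $\ell(\mu)$ is the length of the shortest element of $W\ltimes L$ taking $0$ to $\mu$, and that $\ell(s_a\mu)>\ell(\mu)$ if $a$ is positive and $a(\mu)>0$. A reduced word for that element gives an operator in $H$ restricting to $c_\mu D^\mu$ plus terms with smaller $\ell$. If $P\in\mathcal M$ is homogeneous and $\mu$ is a shift with $\ell(\mu)$ maximal, then (1) gives $P_\mu\in c_\mu K[X]$. By induction, $\mathcal M$ consists exactly of the restrictions of elements of $H$. So $\bS$ is the set of elements of $\mathcal M$ which preserve $K[X]^W$. These are $W$-invariant, which upgrades the vanishing condition from $c_\mu$ to $c_\mu^+$.

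Finally, $|s_a\mu|^2-|\mu|^2$ is a positive multiple of $a(0)a(\mu)$. So (3) follows from (1) and (2).
\end{proof}

To produce difference operators from theta functions, we use a consequence of the definition of $C_x$:
\begin{equation}\label{second}
\text{if }(\lambda,\mu)\in C_x,\text{ then }(\mu,x_2)\le0,\text{ with equality only if }\mu=0.
\end{equation}
With Proposition \ref{walls}(b), this shows that every wall with exponent $(\lambda,0)$ is initial. If $x_1$ is regular, all walls through $(x_1,0)$ have such exponents, so they lie in the hyperplanes $(\beta,x_2)=0$. Let $F=\vartheta_{(\lambda_0,\mu_0)}$. For $x_1$ regular dominant and $x_2$ regular, the limit
\[F^{x_2}=\lim_{\delta\to0}F_{(x_1,\delta x_2)}\]
therefore depends only on the chamber of $x_2$. By Lemma \ref{support}, its exponents satisfy
\begin{equation}\label{bounds}
\lambda\in\conv(W\lambda_0)-\RR_{\ge0}\Phi^+,\qquad\mu\in\conv(W\mu_0)\cap(\mu_0+Q).
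\end{equation}

We expand all rational functions in the $X^{-\beta}$, $\beta\in\Phi^+$. For a root $\beta$, let $\Gamma_\beta$ be conjugation by the formal product $\prod_{k\ge0}c_{\beta+k}$. This is the automorphism which fixes functions and sends $D^\mu$ to $c_\beta c_{\beta+\nu_\beta}\cdots c_{\beta+(r-1)\nu_\beta}D^\mu$ when $(\mu,\beta^\vee)=-r\le0$. A direct calculation gives $c_\beta c_{-\beta-\nu_\beta}=f_\beta(q_\beta^{-1}X^{-\beta})$. By \eqref{conj}, this means
\begin{equation}\label{gauge}
\Gamma_{-\beta}\circ\Ad(g_\beta(X^{-\beta}))=\Gamma_\beta\qquad(\beta\in\Phi^+).
\end{equation}
Hence
\[P(F)=\Big(\prod_{(\beta,x_2)<0}\Gamma_\beta\Big)F^{x_2}\]
is independent of $x_2$. It is a homogeneous difference operator with series as coefficients, and $F\mapsto P(F)$ extends to a ring homomorphism on $\Theta$.

\begin{proposition}\label{inS}
The operator $P=P(F)$ lies in $\bS$.
\end{proposition}

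\begin{proof}
We first show that $P$ preserves $K[X]^W$. Fix a simple root $\alpha$. Let $y_1$ be generic in the facet of the dominant chamber orthogonal to $\alpha$, and let $y_2$ be generic in the hyperplane orthogonal to $\alpha$. As in Proposition \ref{compatible}, localize $F$ at $(y_1,\delta y_2)\in\tau_\alpha$, and then let $\delta\to0$. The $\tau_\alpha$-components of the result are compatible plane families. Let $h$ be its value in the chart $e_1^+$, where $e_1=(\alpha/2,0)$ and $e_2=(0,\alpha/2)$.

We claim that $h=F^{x_2}$, for $x_2$ near $y_2$ with $(\alpha,x_2)>0$. A given coefficient of either series is that of $F$ at
\[(y_1+\epsilon\alpha,\ \delta y_2+\eta\alpha),\qquad0<\eta\ll\epsilon,\delta\ll1,\]
with $\epsilon\ll\delta$ for $h$ and $\delta\ll\epsilon$ for $F^{x_2}$. Only finitely many walls matter, all passing through $(y_1,0)$. Their exponents $(\lambda,\mu)$ therefore have $\mu\in\RR\alpha$. By \eqref{second}, those with $\mu\ne0$ miss the points with $\eta=0$ and $\epsilon>0$. So for small enough $\eta$ we can pass from one regime to the other without crossing them. Nor do we cross those with $\mu=0$, since the chamber of $\delta y_2+\eta\alpha$ does not change. This proves the claim.

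By Lemma \ref{circle}(1), \eqref{charts} and \eqref{gauge}, modulo any power of $\fz$ each $\tau_\alpha$-component of $\Gamma_{-\alpha}h$ is a polynomial in
\[X^{\alpha/2}+X^{-\alpha/2}\qquad\text{and}\qquad c_{-\alpha}D^{\alpha/2}+c_\alpha D^{-\alpha/2}.\]
Both operators preserve $s_\alpha$-invariant Laurent polynomials. For the second, this is because an invariant function cannot have a simple pole along $X^\alpha=1$. The powers of $\fz$ have zero intersection in $\kk[\kappa_\alpha^{\pm1}]$, so $\Gamma_{-\alpha}h$ preserves $s_\alpha$-invariant series.

The other factors $\Gamma_\beta$ in $P$ are indexed by the $s_\alpha$-stable set $(\beta,y_2)<0$. Each is conjugation by a power series, composed with a rescaling of the $D^\mu$ by a character of $L$. Since $s_\alpha$ permutes $\Phi^+\setminus\{\alpha\}$, the product of these series and the product of these characters are $s_\alpha$-invariant. Thus for $G\in K[X]^W$, the series $PG$ is invariant under every simple reflection. Its support is bounded above, so $PG\in K[X]^W$.

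The maps $D^\mu$ on $K[X]^W$ are distinct homomorphisms, hence linearly independent over any field containing $K(X)$. By Cramer's rule the $P_\mu$ are rational, so $P\in\mathcal D$.

It remains to check the zeros. The substitution $\kappa_\alpha\mapsto q_\alpha/\kappa_\alpha$ fixes $\zeta_\alpha$, hence fixes $F$. Denote it by a prime. Choosing $x_2$ with $\mu$ in its closed chamber, we find $P_\mu/c_\mu^+=P'_\mu/(c_\mu^+)'$. By Lemma \ref{residue}(1) applied to $P'$, the right hand side is regular along the zeros of $c^+_\mu$. Lemma \ref{residue}(2) now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mcr}]
Let $B(r)$ be the closed ball of radius $r$ in $L_\RR$. Let $\bS(r,r')$ consist of the $P\in\bS$ whose shifts lie in $B(r')$ and whose coefficients expand with support in $B(r)-\RR_{\ge0}\Phi^+$. By Lemma \ref{residue}(1), these spaces exhaust $\bS$.

Suppose $\mu$ is a shift of maximal norm of $P\in\bS(r,r')$, and write $P_\mu=c^+_\mu G$ with $G\in K[X]^{W_\mu}$. Then $P_{w\mu}=c^+_{w\mu}\,wG$, and $c^+_{w\mu}$ expands as a power series with non-zero constant term. So the dominant conjugate of each exponent of $G$ lies in $B(r)-\RR_{\ge0}\Phi^+$, and therefore in $B(r)$. Running through the dominant $\mu$ in order of decreasing norm gives
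\[\dim_K\bS(r,r')\le\#\big(\{(\lambda,\mu)\in\Lambda:|\lambda|\le r,\ |\mu|\le r'\}/W\big).\]
By Proposition \ref{inS} and \eqref{bounds}, the corresponding operators $P(\vartheta_{(\lambda,\mu)})$ lie in $\bS(r,r')$. They are independent, because at $\kappa_\alpha=1$ they become distinct orbit sums. Hence they form a basis of $\bS(r,r')$, and $\Theta\otimes_RK\cong\bS$.

Along a broken line, $(\mu,x_2)$ is non-increasing. By \eqref{second}, it decreases strictly at any bend which changes $\mu$. Monomials with $\mu=0$ commute, so a broken line which begins and ends with $\mu=0$ is straight. With \eqref{bounds}, this gives $P(\vartheta_{(\lambda,0)})=m_\lambda(X)$.

Exchanging the roles of the two factors, the terms of $\vartheta_{(0,\mu)}$ with $\lambda=0$ are $\sum_{\mu'\in W\mu}D^{\mu'}$. So the constant term in $X$ of $P(\vartheta_{(0,\mu)})$ is
\[\sum_{\mu'\in W\mu}\ \prod_{\beta\in\Phi^+}\kappa_\beta^{-(\mu',\beta^\vee)}D^{\mu'}.\]
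In particular, elements of $\bS(0,r')$ are determined by their constant terms. The operator $m_\mu(Y)$ lies in such a space, since its coefficients are polynomials in the $c_a$. It has the same constant term, by the formula for its eigenvalues on Macdonald polynomials \cite[Section 5.3]{Mac}. Thus $P(\vartheta_{(0,\mu)})=m_\mu(Y)$.

Finally, $SL_2(\ZZ)$ acts on $L\oplus L=L\otimes\ZZ^2$, preserving $\omega$ and commuting with $W$. By Theorem \ref{mthm1}(3), it acts $K$-linearly on $\bS$ and permutes the basis. In the simply laced case, Theorem \ref{mthm2} applies with $u=-\kappa^2/q$.
\end{proof}

\begin{thebibliography}{DKKSS}

\bibitem[Bou1]{Bou1} P. Bousseau, \emph{Quantum mirrors of log Calabi-Yau surfaces and higher-genus curve counting}, Compos. Math. \textbf{156} (2020).

\bibitem[Bou2]{Bou2} P. Bousseau, \emph{Strong positivity for the skein algebras of the 4-punctured sphere and of the 1-punctured torus}, Comm. Math. Phys. \textbf{398} (2023).

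\bibitem[BC]{BC} P. Bousseau and S. Chattopadhyay, \emph{Intrinsic mirror symmetry for orbifold cubic surfaces and the $A_1$ spherical DAHA}, arXiv:2609.38556.

\bibitem[BP]{BP} D. Bullock and J. Przytycki, \emph{Multiplicative structure of Kauffman bracket skein module quantizations}, Proc. Amer. Math. Soc. \textbf{128} (2000).

\bibitem[CPS]{CPS} M. Carl, M. Pumperla and B. Siebert, \emph{A tropical view on Landau-Ginzburg models}, Acta Math. Sin. (Engl. Ser.) \textbf{40} (2024).

\bibitem[CW]{CW} S. Cautis and H. Williams, \emph{Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories}, arXiv:2306.03023.

\bibitem[Ch]{Ch} I. Cherednik, \emph{Double affine Hecke algebras}, London Math. Soc. Lecture Note Ser. 319, Cambridge University Press, 2005.

\bibitem[DM]{DM} B. Davison and T. Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. \textbf{226} (2021).

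\bibitem[DKKSS]{DKKSS} P. Di Francesco, R. Kedem, S. Khoroshkin, G. Schrader and A. Shapiro, \emph{Ruijsenaars wavefunctions as modular group matrix coefficients}, arXiv:2402.14214.

\bibitem[Et]{Et} P. Etingof, \emph{Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. \textbf{17} (2017).

\bibitem[GKV]{GKV} V. Ginzburg, M. Kapranov and E. Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. \textbf{128} (1997).

\bibitem[GHK]{GHK} M. Gross, P. Hacking and S. Keel, \emph{Mirror symmetry for log Calabi-Yau surfaces I}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[GS]{GS} M. Gross and B. Siebert, \emph{The canonical wall structure and intrinsic mirror symmetry}, Invent. Math. \textbf{229} (2022).

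\bibitem[KS1]{KS1} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006.

\bibitem[KS2]{KS2} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in Donaldson-Thomas invariants, integrable systems and mirror symmetry}, Homological mirror symmetry and tropical geometry, Springer, 2014.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge Tracts in Math. 157, Cambridge University Press, 2003.

\bibitem[Mo]{Mo} S. Montgomery, \emph{Fixed rings of finite automorphism groups of associative rings}, Lecture Notes in Math. 818, Springer, 1980.

\bibitem[St]{St} R. Steinberg, \emph{Differential equations invariant under finite reflection groups}, Trans. Amer. Math. Soc. \textbf{112} (1964).

\end{thebibliography}

\end{document}
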